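# The sharp regularity threshold for short geodesics in the space of Kähler potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen, Feldman and Hu proved that Kähler potentials which are small in $C^k$, $k>4$, are joined by a non-degenerate geodesic of class $C^{k-J}$, $J>0$. We remove the loss $J$, reach every $k>2$, and require smallness only in $C^2$. We also determine how small the endpoints must be. The optimal bound on their Hessians is $\pi/k+O(k^{-2})$ on every compact Kähler manifold, and exactly $\sin(\pi/k)$ on flat ones.

## 1. Introduction

Let $(V,\omega)$ be a compact connected Kähler manifold of dimension $n$, and let $S=\{\tau=t+i\theta:0\le t\le 1\}$. The *geodesic* between Kähler potentials $\varphi_0,\varphi_1$ is the upper envelope $\Phi$ of the bounded $\omega$-plurisubharmonic functions on the interior of $S\times V$ whose upper limits on $\{t=j\}$ are at most $\varphi_j$. It is independent of $\theta$ and solves
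$$(\omega+i\partial\bar\partial\Phi)^{n+1}=0.$$
It is *non-degenerate* if $\omega+i\partial\bar\partial\Phi(t,\cdot)>0$ on $V$ for every $t\in[0,1]$.

### Previous results

For smooth endpoints, $\Phi$ is $C^{1,1}$ by Chen [C] and Chu–Tosatti–Weinkove [CTW]. In general it is not $C^2$ (Darvas–Lempert [DL], following Lempert–Vivas [LV]), and it can degenerate (Xiao–Yao [XY]). For nearby endpoints, the best results I know are the following.

* **Chen–Feldman–Hu [CFH].** Let $k>4$ and $0<J<\min\{\frac14,\frac{k-4}4\}$. If $\|\varphi_0\|_{C^k}+\|\varphi_1\|_{C^k}<\varepsilon(V,\omega,k,J)$, then $\Phi$ is non-degenerate and of class $C^{k-J}$.
* **Hu [H2, H3].** The metrics along the geodesic have a positive lower bound if the endpoints are small in $C^2$. The same holds under a convexity condition on affine manifolds with a constant-coefficient metric. These are second-order estimates.
* **Hu [H1].** On a flat one-dimensional torus, for each integer $m\ge3$, there is an analytic potential of size $O(1/m)$ that is not joined to $0$ by a non-degenerate $C^{2m+4}$ geodesic.

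For the related problem over a disc, Yao [Y] proves local regularity with a loss of derivatives. He points out that the Hilbert transform need not preserve joint Hölder regularity in the disc variable and a parameter.

### New results

Let $\mathcal C^k$ be the Hölder–Zygmund space. It consists of the continuous functions whose $m$-th differences with step $y$, for an integer $m>k$, are $O(|y|^k)$ in local coordinates [T]. For $k\notin\mathbb Z$ it is the usual Hölder space $C^k$. For $k\in\mathbb Z$ we have $C^k\subset\mathcal C^k\subset C^{k-J}$ for all $J>0$.

Write locally $\omega=ig_{p\bar q}dz^p\wedge d\bar z^q=i\partial\bar\partial\rho$. We identify real tangent vectors with their $(1,0)$-parts and put $\langle\xi,\zeta\rangle=g_{p\bar q}\xi^p\overline{\zeta^q}$. Let $D$ be the Levi-Civita connection, and let $K$ be the least constant with $|R(\xi,\bar\xi')\zeta|\le K|\xi||\xi'||\zeta|$. Put
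$$\nabla\varphi=g^{p\bar q}\varphi_{\bar q}\partial_p,\qquad(\operatorname{Hess}\varphi)\xi=D_{\xi+\bar\xi}\nabla\varphi,\qquad A_\varphi=I+\operatorname{Hess}\varphi .$$
Thus $\operatorname{Hess}\varphi$ is the Riemannian Hessian, a symmetric real-linear endomorphism, which we measure in operator norm. We have
$$\langle\xi,A_\varphi\xi\rangle=(g_{p\bar q}+\varphi_{p\bar q})\xi^p\overline{\xi^q}+\varphi_{;pq}\xi^p\xi^q .$$
If $A_\varphi>0$, define the *angle* of $\varphi$ by
$$\lambda(\varphi)=\sup_{\xi\ne0}|\arg\langle\xi,A_\varphi\xi\rangle|\in[0,\pi/2).$$
If $\|\operatorname{Hess}\varphi\|_\infty\le\delta<1$, then $\lambda(\varphi)\le\arcsin\delta$.

**Theorem 1.** *For each $n$ and $\Lambda\ge1$ there is $C_0=C_0(n,\Lambda)$ with the following property. Let $k>2$, and let $\varphi_0,\varphi_1\in\mathcal C^k(V)$ satisfy $\Lambda^{-1}\le A_{\varphi_j}\le\Lambda$ and*
$$\frac{\lambda(\varphi_0)+\lambda(\varphi_1)}2+C_0K\max_j\|\nabla\varphi_j\|_\infty^2<\frac\pi k.\tag{1.1}$$
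*Then the geodesic is non-degenerate, belongs to $\mathcal C^k([0,1]\times V)$, and satisfies*
$$\|\Phi\|_{\mathcal C^k}\le C\big(\|\varphi_0\|_{\mathcal C^k}+\|\varphi_1\|_{\mathcal C^k}\big).\tag{1.2}$$
*For any fixed $\alpha\in(0,1)$ with $2+\alpha\le k$, the constant $C$ depends only on $(V,\omega),\Lambda,k,\alpha$, the gap in (1.1), and a bound for $\|\varphi_j\|_{C^{2,\alpha}}$.*

The threshold $\pi/k$ is sharp on every manifold and for every $k$.

**Theorem 2.** *Let $\lambda_0,\lambda_1\in[0,\pi/2)$, and suppose that $\lambda=(\lambda_0+\lambda_1)/2>0$ and $\pi/\lambda\notin\mathbb Z$. There is $\Lambda$ such that, on every $(V,\omega)$ and for every $\varepsilon>0$, there are $\varphi_0,\varphi_1\in C^\infty(V)$ with*
$$\Lambda^{-1}\le A_{\varphi_j}\le\Lambda,\qquad\lambda(\varphi_j)<\lambda_j+\varepsilon,\qquad\|\varphi_j\|_{C^1}<\varepsilon,$$
*for which $\Phi(\frac12,\cdot)$ belongs to no $\mathcal C^k$ with $k>\pi/\lambda$. If $\lambda_0=\lambda_1$, one can also arrange $\|\operatorname{Hess}\varphi_j\|_\infty<\sin\lambda+\varepsilon$.*

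Let $\delta_k(V,\omega)$ be the supremum of those $\delta<1$ for which any two potentials in $\mathcal C^k$ with $\|\operatorname{Hess}\varphi_j\|_\infty\le\delta$ are joined by a non-degenerate $\mathcal C^k$ geodesic.

**Corollary 3.** *There are $c,C>0$, depending only on $(V,\omega)$, such that for all real $k>2$,*
$$\max\Big\{\frac ck,\ \frac\pi k-\frac C{k^2}\Big\}\le\delta_k(V,\omega)\le\sin\frac\pi k .$$
*If $\omega$ is flat, then $\delta_k(V,\omega)=\sin(\pi/k)$.*

In particular, Theorem 1 contains the main theorem of [CFH], with $\varepsilon$ independent of $J$. We make no claim about the case of equality in (1.1).

### Method

We use the Monge–Ampère foliation of Semmes [S] and Donaldson [D]. A weighted $L^2$ estimate shows that its leaves separate at most like $e^{\beta|\theta|}$, where $\beta$ is essentially the left side of (1.1). Harmonic measure on the strip decays like $e^{-\pi|\theta|}$. This leads to the condition $k\beta<\pi$, which is analogous to the spectral gap condition for invariant manifolds [HPS].

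To avoid losing derivatives, we feed in the boundary data one scale at a time, in the spirit of Nash [N]. The smoothing scale depends on $\theta$ and equals the separation $he^{\beta|\theta|}$ of neighbouring leaves. As in [CFH, §2.2.2], we integrate leafwise harmonic functions along a path of boundary data. No Nash–Moser iteration is needed.

## 2. Solutions over the disc

Let $\hat S=S\cup\{\pm i\infty\}$, with the smooth structure given by its conformal identification with the closed disc. Given $F\in C^\infty(\partial\hat S\times V)$, a *regular solution* is a function $\Phi\in C^\infty(\hat S\times V)$ with boundary values $F$ such that $\Omega=\omega+i\partial\bar\partial\Phi$ satisfies $\Omega^{n+1}=0$ and has positive restriction $\omega_\tau$ to every fibre $\{\tau\}\times V$.

The kernel of the closed form $\Omega\ge0$ defines a foliation by complex curves transverse to the fibres. Since $V$ is compact and $\hat S$ is simply connected, the leaves are graphs of holomorphic maps $f(\cdot,x):\hat S\to V$. We label them by $f(\frac12,x)=x$. Each $f(\tau,\cdot)$ is a diffeomorphism, and Cartan's formula gives
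$$f(\tau,\cdot)^*\omega_\tau=\omega_{1/2}.\tag{2.1}$$
Put $u=\rho+\Phi$ and $f'=\partial_\tau f$. The condition that the graph of $f$ be tangent to $\ker\Omega$ is equivalent to
$$u_{p\bar\tau}+u_{p\bar q}\overline{f'^q}=0,\qquad u(\tau,f(\tau))\text{ is harmonic}.\tag{2.2}$$

This gives *comparison along leaves*: if $\underline\Phi$ is bounded and $\omega$-plurisubharmonic, then $\underline\Phi-\Phi$ is subharmonic on each leaf of $\Phi$. In particular, regular solutions are unique.

Following [D], let $W$ be the manifold $T^{1,0}V=\{(z,P)\}$ with holomorphic coordinates
$$z^p,\qquad y_p=\rho_p(z)+g_{p\bar q}\overline{P^q}.$$
The transition maps are holomorphic because differences of local potentials are pluriharmonic. A map $U=(f,P)$ into $W$ is holomorphic exactly when
$$\partial_{\bar\tau}f=0,\qquad D_\tau P=-f'.\tag{2.3}$$
By (2.2), every leaf lifts to a holomorphic map $U=(f,\nabla\Phi(\tau,f))$. Its boundary condition is $P=\nabla F(\tau,f)$.

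**Lemma 4** (Donaldson [D]). *Let $F^a$ be a smooth family of boundary data. If there is a regular solution for $a=a_0$, then there are regular solutions for $a$ near $a_0$, depending smoothly on $a$.*

*Proof.* We recall the argument because we need the dependence on $a$. The graph of $\nabla\Phi(\tau,\cdot)$ is totally real in $W$, since $(u_{p\bar q})$ is invertible. Hence the $2n$ real partial derivatives $\partial_xU$ form a holomorphic frame of $U^*TW$.

In this frame the linearized problem is $Y\mapsto(\bar\partial Y,\operatorname{Im}Y|_{\partial\hat S})$ for $Y:\hat S\to\mathbb C^{2n}$. It is onto in Hölder spaces, with kernel $\mathbb R^{2n}$. The normalization $f(\frac12)=x$ makes it invertible. The implicit function theorem, elliptic regularity and compactness of $V$ give a smooth family $U^a(\tau,x)$ of holomorphic discs satisfying the boundary conditions. The maps $f^a(\tau,\cdot)$ remain diffeomorphisms.

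Suppress $a$, and define $\Phi(\tau,f(\tau,x))=v(\tau,x)$, where
$$v_{\tau\bar\tau}=-|f'|^2,\qquad v=F(\tau,f)\ \text{ on }\partial\hat S.\tag{2.4}$$
Then $v+\rho(f)$ is harmonic. The function
$$\partial_xv-2\operatorname{Re}\langle\partial_xf,P\rangle=\partial_x(v+\rho(f))-2\operatorname{Re}(y_p\partial_xf^p)$$
is harmonic and vanishes on the boundary. Therefore $P=\nabla\Phi(\tau,f)$. Now (2.2) follows, and hence $\Omega^{n+1}=0$. Positivity on the fibres persists by continuity. ∎

Represent a tangent vector $Y=\partial_sU$ of $W$ by the pair
$$\xi=\partial_sf,\qquad\zeta=\xi+D_sP,$$
and write $|Y|^2=|\xi|^2+|\zeta|^2$. Differentiating (2.3) in $s$ and using $D_sf'=D_\tau\xi$ shows that every local holomorphic section of $U^*TW$ is annihilated by
$$\mathcal LY=\big(D_{\bar\tau}\xi,\ D_\tau\zeta-R(f',\bar\xi)P\big).$$
The linearized boundary condition is $\zeta=A_F\xi$. For $Y=\partial_xU$ we have $\zeta=A_{\Phi(\tau,\cdot)}\xi$ at every $\tau$.

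## 3. The weighted estimate

Fix $\Lambda\ge1$, $\epsilon>0$, $L\ge0$ and $\lambda_0,\lambda_1\in[0,\frac\pi2-\frac1{2\Lambda^2}]$. Let
$$\mathcal A_j=\{\varphi\in C^\infty(V):(2\Lambda)^{-1}\le A_\varphi\le2\Lambda,\ \lambda(\varphi)\le\lambda_j,\ |\nabla\varphi|\le\epsilon\}.$$
This set is convex and contains $0$. Call $F$ *admissible* if
$$F(j+i\theta,\cdot)\in\mathcal A_j,\qquad|\nabla\partial_\theta F|\le5\epsilon,\qquad F=0\ \text{ for }|\theta|\ge L.$$

In this section $U=(f,P)$ is a lifted leaf of a regular solution with admissible data, and **all constants depend only on $n$ and $\Lambda$**. Put
$$d=\min(t,1-t),\qquad\kappa=K\sup_S\big(|P|^2+d|f'|^2\big).$$
We use the standard interior estimate for $\bar\partial$: if $|\partial_{\bar\tau}Z|\le\varrho^{-1}|Z|+g$ on a disc $\Delta_\varrho$ of radius $\varrho$, then
$$\sup_{\Delta_{\varrho/2}}|Z|\le C\big(\varrho^{-1}\|Z\|_{L^2(\Delta_\varrho)}+\varrho\sup g\big).\tag{3.1}$$
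For a given $\beta\in(0,\pi/2]$, write
$$[Y]_t=\|e^{-\beta|\theta|}Y(t+i\theta)\|_{L^2(d\theta)},\qquad[Y]_\partial=[Y]_0+[Y]_1,\qquad\|Y\|=\sup_t[Y]_t .$$

**Lemma 5.** *There is $c_1\in(0,1]$ with the following property. Suppose that $\eta>0$, $\lambda_j+\eta\le\beta_j\le\pi/2$ and $\kappa\le c_1\eta$. Put $\beta=(\beta_0+\beta_1)/2$. For a section $Y=(\xi,\zeta)$ smooth on $\hat S$, let*
$$r=(\zeta-A_F\xi)|_{\partial S},\qquad E=[r]_\partial+\|\mathcal LY\|+\sup_{|\tau-1/2|\le1/4}|\mathcal LY|.$$
*Then:*

*(a) $\|Y\|\le C\eta^{-1}\big(|\xi(\frac12)|+E\big)$.*

*(b) If $E=0$, then $\operatorname{Re}\langle\xi,\zeta\rangle(\frac12)\ge c\eta|\xi(\frac12)|^2$.*

*Proof.* **Step 1: control by boundary values.** Choose a unitary frame of $f^*T^{1,0}V$ that is parallel along $t=\frac12$ and along each segment $\theta=\text{const}$. The connection form is $\Gamma\,d\theta$, and $|\partial_t\Gamma|\le C\kappa/d$. Hence $|\Gamma|\le C\kappa d^{-1/2}$. In this frame $Z=(\xi,\bar\zeta)$ satisfies
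$$|\partial_{\bar\tau}Z|\le C\kappa d^{-1/2}|Z|+|\mathcal LY|.\tag{3.2}$$

Let $G(\tau)=e^{\tau^2}/\tau$. We claim that convolution in $\theta$ with $G(s+i\theta)$ is bounded on $L^2(e^{-2\beta|\theta|}d\theta)$, uniformly in $0<|s|\le1$ and $\beta\le\pi/2$. Without the weight, this holds because $1/(s+i\theta)$ has uniformly bounded Fourier transform, while the Fourier transform of $e^{(s+i\theta)^2}$ is uniformly bounded in $L^1$. Conjugating by the weight changes the kernel by at most $Ce^{-(\theta-\theta')^2+2|\theta-\theta'|}$, which proves the claim.

The Cauchy–Pompeiu formula on $S$ with kernel $G$ therefore gives
$$\|Z\|\le C\Big([Z]_\partial+\int_0^1[\partial_{\bar\tau}Z]_t\,dt\Big).$$
Since $d^{-1/2}$ is integrable, the first term on the right of (3.2) can be absorbed when $c_1$ is small. Using also (3.1), we obtain
$$M:=\|Y\|+\sup_{|\tau-1/2|\le1/8}|Y|\le C([\xi]_\partial+E).\tag{3.3}$$

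**Step 2: a holomorphic multiplier.** Put
$$\gamma=\pi-2\beta,\qquad w(\tau)=\sin(\beta_0+\gamma\tau),\qquad Q=\langle\xi,\zeta\rangle.$$
Then $|w|\le\cosh\gamma\theta$, $0<w(\frac12)\le1$, and
$$w(j+i\theta)=\sin\beta_j\cosh\gamma\theta+(-1)^ji\cos\beta_j\sinh\gamma\theta .$$
On $t=j$ we have $|\arg\langle\xi,A_F\xi\rangle|\le\lambda_j$, so
$$\operatorname{Re}(wQ)\ge\cosh\gamma\theta\,\Big(\frac{\sin(\beta_j-\lambda_j)}{2\Lambda}|\xi|^2-|\xi||r|\Big).\tag{3.4}$$
In the interior, $\partial_{\bar\tau}Q=\langle D_{\bar\tau}\xi,\zeta\rangle+\langle\xi,D_\tau\zeta\rangle$, so
$$|\partial_{\bar\tau}Q|\le2|Y||\mathcal LY|+\kappa d^{-1/2}|Y|^2.$$

Since $Q$ is bounded and $\gamma<\pi$, we may apply the Cauchy–Pompeiu formula with kernel $\pi/\sin\pi(\tau-\frac12)$. It gives
$$(wQ)(\tfrac12)=\sum_{j=0,1}\int_{\mathbb R}\frac{(wQ)(j+i\theta)}{2\cosh\pi\theta}\,d\theta-\int_S\frac{w\,\partial_{\bar\tau}Q}{\sin\pi(\tau-\frac12)}\,dt\,d\theta.\tag{3.5}$$
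The ratio $\cosh\gamma\theta/\cosh\pi\theta$ is within a factor $2$ of $e^{-2\beta|\theta|}$. Splitting the last integral at $|\tau-\frac12|=\frac18$ bounds it by $C(ME+\kappa M^2)$. Thus (3.4) gives
$$c\eta[\xi]_\partial^2\le w(\tfrac12)\operatorname{Re}Q(\tfrac12)+C(ME+\kappa M^2).$$
By (3.3), if $c_1$ is small enough,
$$c\eta M^2\le w(\tfrac12)\operatorname{Re}Q(\tfrac12)+C(ME+E^2).$$
This proves (b). Since $|Q(\frac12)|\le M|\xi(\frac12)|$, it also proves (a). ∎

**Lemma 6.** *There is $C_1$ such that, if $\kappa\le c_1/(2\Lambda^2)$, then $\kappa\le C_1K\epsilon^2$. Moreover, in this case*
$$|P|\le\epsilon,\qquad|\partial_\theta U|\le C\epsilon\,d^{-1/2}\,\Theta(\theta),\qquad\text{where }\Theta(\theta)=\min\{1,e^{-\pi(|\theta|-L)/2}\}.\tag{3.6}$$

*Proof.* By (2.3), $D_{\bar\tau}D_\tau P=0$. Hence
$$\partial_\tau\partial_{\bar\tau}|P|^2=|f'|^2+|D_{\bar\tau}P|^2+\langle P,R(f',\overline{f'})P\rangle\ge\tfrac12|f'|^2.\tag{3.7}$$
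So $|P|^2$ is at most $\epsilon^2$ times the harmonic measure of $\partial S\cap\{|\theta|\le L\}$. This gives $|P|\le\epsilon$ and $|P|\le C\epsilon\Theta$.

Fix $\theta_0$. Integrating (3.7) against a cutoff bounds the $L^2$ norm of $f'$ on the disc of radius $\frac14$ about $\frac12+i\theta_0$ by $C\epsilon\Theta(\theta_0)$. Since $D_{\bar\tau}f'=0$, estimate (3.1) in the frame above yields
$$|f'(\tfrac12+i\theta_0)|\le C\epsilon\Theta(\theta_0).$$

The section $Y=\partial_\theta U$ is holomorphic and smooth on $\hat S$. It has $\xi=if'$ and $r=\nabla\partial_\theta F$. In particular $|r|\le5\epsilon$, and $r=0$ for $|\theta|\ge L$. Apply Lemma 5(a), translated by $i\theta_0$, with $\beta_j=\pi/2$ and $\eta=1/(2\Lambda^2)$. We get
$$\sup_t\|e^{-\pi|\theta-\theta_0|/2}Y(t+i\theta)\|_{L^2(d\theta)}\le C\epsilon\Theta(\theta_0).$$
The $L^2$ norm of $Y$ on the disc of radius $d/2$ about $t+i\theta_0$ is therefore at most $C\epsilon d^{1/2}\Theta(\theta_0)$. Now (3.1) and (3.2) give (3.6), and (3.6) gives the bound on $\kappa$. ∎

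## 4. A path of boundary data

Assume the hypotheses of Theorem 1, with
$$C_2=C_1/c_1,\qquad C_0=8\Lambda^2C_2.$$
For a small $\delta>0$, put
$$\lambda_j=\lambda(\varphi_j)+\delta,\qquad\epsilon=\max_j\|\nabla\varphi_j\|_\infty+\delta,\qquad\eta=C_2K\epsilon^2+\delta,$$
$$\beta_j=\lambda_j+\eta,\qquad\beta=\tfrac12(\beta_0+\beta_1).$$
We have $\cos\lambda(\varphi_j)\ge\Lambda^{-2}$, so $\lambda(\varphi_j)\le\frac\pi2-\Lambda^{-2}$. By (1.1) we can fix $\delta$ so that
$$\eta<\frac1{4\Lambda^2},\qquad\lambda_j\le\frac\pi2-\frac1{2\Lambda^2},\qquad\beta_j\le\frac\pi2,\qquad k\beta<\pi.\tag{4.1}$$
From now on, constants may depend on the data listed after (1.2) and on the orders of derivatives. Put $N=\|\varphi_0\|_{\mathcal C^k}+\|\varphi_1\|_{\mathcal C^k}$.

Let $\mathcal S_b$ be the usual smoothing operator at scale $e^{-b}$. It is built from a partition of unity and Fourier multipliers $\psi(e^{-b}\,\cdot)$, where $\psi\in C_c^\infty$ is real, even and equal to $1$ near $0$. Its $b$-derivatives have multipliers supported in annuli. The Littlewood–Paley characterization of $\mathcal C^s$ [T] gives
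$$\|\partial_b^l\mathcal S_b\varphi\|_{C^m}\le Ce^{(m-s)b}\|\varphi\|_{\mathcal C^s}\qquad(l\ge1,\ m\ge0,\ b\ge0).$$

Fix a smooth function $\chi$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$, with $0\le\chi'\le2$. Set $\varphi_j^b=\chi(b)\mathcal S_{b+b_0}\varphi_j$. For a fixed, sufficiently large $b_0$, we have $\varphi_j^b\in\mathcal A_j$ and $|\nabla\partial_b\varphi_j^b|\le3\epsilon$ for all $b$. Also $\varphi_j^b\to\varphi_j$ in $C^2$ as $b\to\infty$, and
$$\|\varphi_j^b\|_{C^{2,\alpha}}\le C,\qquad\|\partial_b^l\varphi_j^b\|_{C^m}\le C\min\{e^{(m-2-\alpha)b},\,Ne^{(m-k)b}\}\quad(l\ge1).\tag{4.2}$$

For $a\ge0$, define
$$F^a(j+i\theta,\cdot)=\varphi_j^{\,b},\qquad\text{where }b=a-\beta\sqrt{1+\theta^2},$$
and put
$$L=a/\beta,\qquad h=e^{-a},\qquad H(\theta)=\min\{1,he^{\beta|\theta|}\}.$$
The $F^a$ form a smooth family of admissible data on $\partial\hat S\times V$, and $F^0=0$. Where $b\ge0$, the smoothing scale $e^{-b}$ is comparable to $H$. Splitting the integral at $|\theta|=L$ gives
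$$\|e^{-\beta|\theta|}H^{1+\alpha}\|_{L^2(\mathbb R)}\le Ch.\tag{4.3}$$

Let $[0,a_*)$ be the maximal interval on which regular solutions $\Phi^a$ exist. By Lemma 4 and uniqueness, $a_*>0$ and $\Phi^a$ depends smoothly on $a$.

For the leaf with a given label, $\kappa$ is continuous in $a$ and vanishes at $a=0$. Since $C_1K\epsilon^2\le c_1\eta<c_1/(2\Lambda^2)$, Lemma 6 and continuity show that $\kappa\le c_1\eta$ for all $a<a_*$. Thus Lemma 5, with the weight $\beta$ just chosen, and estimates (3.6) and (3.7) hold for all $a<a_*$.

## 5. Derivatives of the leaves

Constants in this section are independent of $a<a_*$. Put $\nu=\alpha/2$.

### Patches

To each $\tau_1=t_1+i\theta_1\in\hat S$ we attach a holomorphic coordinate $\sigma$, in which the nearby boundary is the real axis:

* If $|\theta_1|\le L+1$, take $\sigma=i\tau$ when $t_1\le\frac12$, and $\sigma=i(1-\tau)$ otherwise.
* If $\pm\theta_1>L+1$, including $\tau_1=\pm i\infty$, take $\sigma=\pm e^{\pm i\pi\tau+\pi L}$.

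A *patch* of radius $\varrho\le\frac14$ is a set
$$B_\varrho=\{|\sigma-\sigma(\tau_1)|<\varrho,\ \operatorname{Im}\sigma\ge0\}.$$
Patches of the second kind are called *end patches*. On them $F^a=0$ and $H=1$. On any patch, $H$ varies by a bounded factor.

On an end patch, $\Theta=|\sigma|^{1/2}$, $|d\sigma/d\tau|=\pi|\sigma|$ and $\operatorname{Im}\sigma\le\pi d|\sigma|$. Hence (3.6) gives, on patches of both kinds,
$$|\partial_\sigma U|\le C(\operatorname{Im}\sigma)^{-1/2}.\tag{5.1}$$
Integrating along vertical and horizontal segments shows that $U$ is uniformly $C^{1/2}$ in $\sigma$.

Fix a finite atlas of coordinate balls on $V$, with coordinates and potentials $\rho$ defined beyond their closures. On a patch of sufficiently small fixed radius, each lifted leaf lies in one of the corresponding charts of $W$. With $s=\operatorname{Re}\sigma$, the boundary condition reads
$$y=\Psi(s,f),\qquad\Psi=\partial_z(\rho+F^a).$$
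By (4.2), the derivatives of $\Psi$ in $(s,z)$ satisfy
$$\|D^l\Psi\|_{C^0}\le CH^{1+\alpha-l}\quad(l\ge2),\qquad\|D^l\Psi\|_{C^\alpha}\le CH^{1-l}\quad(l\ge1).\tag{5.2}$$
For the first bound, integrate (4.2) in $b$ when all derivatives are in $z$, and use it directly otherwise. The second bound follows by interpolation when $l\ge2$. When $l=1$, it follows from the $C^{2,\alpha}$ bound and the boundedness of $\partial_sD\Psi$.

We need the following classical Schauder estimate.

**Lemma 7.** *Let $Z_1,Z_2:B_\varrho\to\mathbb C^n$ be holomorphic and smooth up to the real axis. Suppose that $Z_2=\mathsf aZ_1+\mathsf b\overline{Z_1}+r$ on that axis. Then*
$$\|(Z_1,Z_2)\|_{C^\nu(B_{\varrho/2})}\le C\big(\|(Z_1,Z_2)\|_{L^1(B_\varrho)}+\|r\|_{C^\nu}\big),$$
*where $C$ depends only on $n,\nu,\varrho$ and the $C^\nu$ norms of the matrices $\mathsf a,\mathsf b,\mathsf b^{-1}$.*

*Proof.* For constant coefficients, consider the function equal to $\mathsf b^{-1}(Z_2-\mathsf aZ_1)$ above the axis and to $\overline{Z_1(\bar\sigma)}$ below it. It is holomorphic off the axis and has jump $\mathsf b^{-1}r$. The estimate follows from the Plemelj–Privalov theorem and interior estimates. The general case follows by freezing coefficients on small half-discs and interpolating $C^0$ between $C^\nu$ and $L^1$. ∎

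Let $\mathcal D^\mu$ denote a product of $|\mu|$ operators chosen from
$$h\partial_s,\quad h\partial_{x_1},\ \dots,\ h\partial_{x_{2n}},$$
where the $x_i$ are real coordinates for the label of the leaf. We apply these operators to the coordinate expression $(f,y)$ of $U$. The results are holomorphic in $\sigma$.

**Proposition 8.** *For each $m\ge1$ there are $\varrho_m,C_m>0$ such that, for every $x\in V$ and every patch $B$ of radius $\varrho_m$,*
$$\|\mathcal D^\mu U(\cdot,x)\|_{C^\nu(B)}\le C_mH\qquad(1\le|\mu|\le m).\tag{5.3}$$

*Proof.* We use induction on $m$. Suppose the estimates of order less than $m$ hold on patches of radius $\varrho$. For $m=1$ this assumption is empty. Let $|\mu|=m$ and $Y_B=\mathcal D^\mu U$. Differentiating the boundary condition gives
$$\mathcal D^\mu y=\Psi_z\,\mathcal D^\mu f+\Psi_{\bar z}\,\overline{\mathcal D^\mu f}+r_\mu.\tag{5.4}$$
The coefficients are bounded in $C^\nu$, by (5.2) and the $C^{1/2}$ bound on $f$. The matrix $\Psi_{\bar z}=(g_{p\bar q}+F^a_{p\bar q})$ is uniformly positive.

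If $m=1$, then $r_\mu=h\Psi_s$ for the $s$-derivative, and $r_\mu=0$ for an $x$-derivative. If $m\ge2$, then $r_\mu$ is a sum of terms
$$D^l\Psi(s,f)\big[\mathcal D^{\mu_1}(s,f),\dots,\mathcal D^{\mu_l}(s,f)\big],\qquad l\ge2,\quad1\le|\mu_i|<m.$$
Each of the $l$ arguments is $O(H)$ in $C^\nu$, by induction and because $h\le H$. Therefore (5.2) gives
$$\|r_\mu\|_{C^\nu}\le CH\quad(m\ge1),\qquad|r_\mu|\le CH^{1+\alpha}\quad(m\ge2).\tag{5.5}$$
By Lemma 7, it suffices to prove
$$\|Y_B\|_{L^1(B_{\varrho/2})}\le CH.\tag{5.6}$$

*Case 1: $\mathcal D^\mu$ contains $h\partial_s$.* For $m=1$, use (5.1). For $m\ge2$, write $Y_B=h\partial_\sigma Y'$, where $Y'$ is holomorphic and $\|Y'\|_{C^\nu(B_\varrho)}\le CH$. Cauchy's estimate gives $|Y_B|\le CH(\operatorname{Im}\sigma)^{\nu-1}$ on $B_{\varrho/2}$, and (5.6) follows.

*Case 2: $\mathcal D^\mu=(h\partial_x)^\mu$.* Use the same coordinates for $x$ on all patches, and regard $Y_B$ as a holomorphic section of $U^*TW$ over $B$. Under a change of chart of $W$, it transforms as a vector, up to products of at least two derivatives of lower order. Hence
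$$|Y_B-Y_{B'}|\le CH^2\quad\text{on }B\cap B'.$$

Choose a smooth partition of unity $\chi_B$ on $\hat S$, subordinate to patches of radius $\varrho$, with bounded overlap and $|\partial_\tau\chi_B|\le C$. These bounds can be taken independent of $L$. Put $Y=\sum\chi_BY_B$. Since $\mathcal LY_B=0$ and $\sum d\chi_B=0$, we have
$$|\mathcal LY|\le CH^2,\qquad|Y-Y_B|\le CH^2\ \text{ on every patch }B\text{ of radius }\varrho.$$

The boundary defect $\zeta-A_F\xi$ of $Y_B$ is the vector corresponding to the covector $r_\mu$ under the metric. Indeed, the two defects are real-linear in $Y_B$, vanish on the tangent space of the graph of $\nabla F$, and correspond to each other on vertical vectors. So $Y$ satisfies $|\zeta-A_F\xi|\le CH^{1+\alpha}$ on $\partial S$. Finally, $f(\frac12,x)=x$ gives $|\xi(\frac12)|\le Ch$.

Lemma 5(a) and (4.3) now yield $\|Y\|\le Ch$. On a patch of the first kind this gives $\|Y\|_{L^1(B)}\le Che^{\beta|\theta_1|}\le CH$. On an end patch it gives
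$$\|Y\|_{L^1(B)}\le C\int_{|\theta|\ge L}|Y|e^{-2\pi(|\theta|-L)}\,dt\,d\theta\le Che^{\beta L}=C.$$
This proves (5.6) and completes the induction. ∎

## 6. Proof of Theorem 1

Write $S_T=S\cap\{|\theta|\le T\}$. On $S_T$ we have $H\le C_Th$.

### Step 1. Non-degeneracy

Lemma 5(b), applied to first variations of the label $x$, gives $A_{\Phi^a(1/2,\cdot)}\ge c$. Hence $\omega_{1/2}\ge c\,\omega$. Along a leaf put
$$\ell(\tau)=\log\frac{\omega_\tau^n}{\omega^n}(f(\tau)).$$
We bound $\ell$ from above by a known curvature argument, which goes back to Bedford–Burns [BB].

Let $Z(\tau)$ be a local holomorphic $\mathbb C^n$-valued function. The function
$$\varsigma\mapsto\partial_\tau\partial_{\bar\tau}\,u(\tau,f+\varsigma Z)$$
is nonnegative and vanishes at $\varsigma=0$. Applying $\partial_\varsigma\partial_{\bar\varsigma}$ at $0$ shows that $u_{p\bar q}Z^p\overline{Z^q}$ is subharmonic. Thus the metric $(u_{p\bar q})$ on $f^*T^{1,0}V$ has seminegative curvature, and $\log\det(u_{p\bar q})$ is subharmonic along the leaf.

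It follows that $\ell_{\tau\bar\tau}\ge-nK|f'|^2$. By (3.7), $\ell+2nK|P|^2$ is subharmonic. The maximum principle gives $\ell\le C$.

By (2.1), the Jacobian of $f(\tau,\cdot)$ equals $e^{\ell(1/2)-\ell(\tau)}$, so it is at least $c$. On $S_T$, Proposition 8 gives $|\partial_xU|\le C_T$. Therefore $(\partial_xf)^{-1}$ and $A_{\Phi^a(\tau,\cdot)}$ are bounded there. The upper bound on the Jacobian also bounds $\ell$ from below. Consequently
$$|(\partial_xf)^{-1}|\le C_T,\qquad C_T^{-1}\omega\le\omega_\tau\le C_T\,\omega\qquad(\tau\in S_T),\tag{6.1}$$
uniformly in $a$.

### Step 2. Existence for all $a$

Suppose $a_*<\infty$. Then $h$ is bounded below and $L$ is bounded. Proposition 8 bounds $U^a$ in every $C^m(\hat S\times V)$, and the proof of (6.1) applies on all of $\hat S$. By (2.4), $\Phi^a$ is bounded in every $C^m(\hat S\times V)$.

A subsequence therefore converges to a regular solution at $a=a_*$. Lemma 4 then contradicts maximality. Thus $a_*=\infty$.

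### Step 3. The derivative in $a$

We claim that for every integer $m\ge0$,
$$\|\partial_a\Phi^a\|_{C^m(S_T\times V)}\le C_{m,T}\,N\,e^{(m-k)a}.\tag{6.2}$$
Differentiating the equation gives $\Omega^n\wedge i\partial\bar\partial(\partial_a\Phi^a)=0$. Hence
$$v(\tau,x)=(\partial_a\Phi^a)(\tau,f(\tau,x))$$
is harmonic in $\tau$. Its boundary values are $v_\partial=(\partial_aF^a)(\tau,f)$.

By (4.2), the derivatives of $\partial_aF^a$ of order $l$ in $(\theta,z)$ are bounded by $CNH^{k-l}$. They vanish for $|\theta|\ge L$. The chain rule and (5.3) give, for every $\mu$ including $\mu=0$,
$$|\mathcal D^\mu v_\partial|\le CNH^k\le CNh^k\cosh(k\beta\theta).\tag{6.3}$$
Because $k\beta<\pi$, the harmonic function
$$\frac{\cos\big(k\beta(t-\frac12)\big)}{\cos(k\beta/2)}\cosh(k\beta\theta)$$
is positive on $S$. Use it as a barrier for the bounded harmonic function $(h\partial_x)^\mu v$. This gives
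$$|(h\partial_x)^\mu v|\le C_TNh^k\quad\text{on }S_{T+1}.$$

Now rescale discs and half-discs of radius comparable to $h$ to unit size. By (6.3), all derivatives of the rescaled boundary values of $(h\partial_x)^\mu v$ are $O(Nh^k)$. Interior and boundary estimates for harmonic functions then give
$$|\partial_{\tau,x}^mv|\le CNh^{k-m}\quad\text{on }S_T\times V,$$
where $\partial^m_{\tau,x}$ is any derivative of order $m$ in $t,\theta,x$.

By (5.3) and holomorphicity, the derivatives of order $m\ge1$ of the map $(\tau,x)\mapsto(\tau,f(\tau,x))$ are $O(h^{1-m})$ on $S_T\times V$. By (6.1), the same holds for its inverse. Composing $v$ with this inverse proves (6.2).

### Step 4. The limit

Since $k>2$ and $\Phi^0=0$, estimate (6.2) shows that $\Phi^a$ converges in $C^2(S_T\times V)$ for every $T$. Call the limit $\Phi$. For an integer $m>k$ we have, on $S_T\times V$,
$$\|\Phi-\Phi^a\|_{C^0}\le CNe^{-ka},\qquad\|\Phi^a\|_{C^m}\le CNe^{(m-k)a}.$$
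Taking $e^{-a}=|y|$ shows that the $m$-th differences of $\Phi$ with step $y$ are at most $CN|y|^k$. Thus $\Phi\in\mathcal C^k$, with the bound (1.2).

The limit has boundary values $\varphi_j$ and is $\omega$-plurisubharmonic. It is non-degenerate by (6.1). It is bounded, because the maximum principle gives $|\Phi^a|\le\sup|F^a|\le C$.

Finally, let $\underline\Phi$ be any competitor in the envelope that defines the geodesic. By comparison along the leaves of $\Phi^a$, the difference $\underline\Phi-\Phi^a$ is at most the Poisson integral of $\sup_V|\varphi_j-F^a(j+i\theta,\cdot)|$. This integral tends to $0$ by dominated convergence. Hence $\underline\Phi\le\Phi$, and $\Phi$ is the geodesic. ∎

### The leaves of the geodesic

We record some consequences for the next section. By (5.3) with $m=1$, a subsequence of $U^a$ converges locally uniformly on $S\times V$. The limit $U=(f,\nabla\Phi(\tau,f))$ is holomorphic in $\tau$ and satisfies (2.2) in the interior. In particular, comparison holds along its leaves. It also has the following properties.

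**(L1)** The map $U(\tau,\cdot)$ is Lipschitz with constant $Ce^{\beta|\theta|}$, where $\beta<\pi/2$. Its difference quotients in $x$ are locally bounded in $C^\nu$ as functions of $\tau\in S$.

**(L2)** The vector field $X(x)=\partial_\theta f(\frac12,x)$ is Lipschitz. Its flow is $g_\theta(x)=f(\frac12+i\theta,x)$, and $f(\tau+i\theta,x)=f(\tau,g_\theta x)$.

Property (L1) is the limit of (5.3). Cauchy's estimate then shows that $X$ is Lipschitz. Since $\Phi$ is independent of $\theta$, (2.2) identifies $g_\theta$ as the flow of $X$. The last identity holds on $t=\frac12$, and hence everywhere by holomorphicity.

## 7. Sharpness

As in [LV, H1], we work near a constant leaf. Hu [H1] found a resonance between Taylor coefficients there. We treat the non-resonant case and compare two geodesics whose data have identical Taylor series. Their difference turns out to vanish to the non-integer order $\pi/\lambda$.

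### Proof of Theorem 2

**Step 1. The endpoints.** Choose normal coordinates $z$ centred at a point of $V$, with $\rho=|z|^2+O(|z|^4)$. Let $A_0,A_1$ be the real-linear maps of $\mathbb C^n$ that fix the last $n-1$ coordinates and act on the first by
$$A_0\xi=\xi-i\sin\lambda_0\,\bar\xi,\qquad A_1\xi=\frac{\cos\lambda_0}{\cos\lambda_1}\big(\xi+i\sin\lambda_1\,\bar\xi\big).$$
They are symmetric and positive, with angles $\lambda_0$ and $\lambda_1$. If $\lambda_0=\lambda_1$, then $\|A_j-I\|=\sin\lambda$.

For large $R$, put
$$\chi_R(z)=\chi\big(R^{-1}\log|z|^{-1}-1\big),\qquad\varphi_j=\chi_R\cdot\operatorname{Re}\langle z,(A_j-I)z\rangle_{\mathbb C^n}.$$
The cutoff is supported in $|z|\le e^{-R}$ and equals $1$ near $0$. It satisfies $|z||D\chi_R|+|z|^2|D^2\chi_R|\le C/R$. Hence, uniformly as $R\to\infty$,
$$\|\varphi_j\|_{C^1}\to0,\qquad A_{\varphi_j}=(1-\chi_R)I+\chi_RA_j+o(1).$$

Let $\psi\in C^\infty(V)$ be positive away from $0$, vanish to infinite order at $0$, and be sufficiently small in $C^2$. For large $R$, both pairs $(\varphi_0,\varphi_1)$ and $(\varphi_0,\varphi_1+\psi)$ satisfy the bounds in Theorem 2. Since $\lambda<\pi/2$, they also satisfy (1.1) for some exponent greater than $2$.

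Let $\Phi$ and $\tilde\Phi$ be their geodesics, and put
$$w=(\tilde\Phi-\Phi)(\tfrac12,\cdot).$$
It suffices to show that $w$ belongs to no $\mathcal C^k$ with $k>\pi/\lambda$. One of the two pairs then has the required property.

**Step 2. The flow near $0$.** This step applies to both geodesics. Choose $\delta\in(0,1)$ with $A_j\ge1-\delta$. For large $R$, the function $-\delta\chi_R|z|^2$ is $\omega$-plurisubharmonic and lies below both endpoints, so it lies below the geodesic. Convexity in $t$ bounds the geodesic above by the linear interpolation of its endpoints. Thus the geodesic is $O(|z|^2)$ for each $t$. By (2.2), $X(0)=0$, so the leaf through $0$ is constant and $y=0$ along it.

Let $x_i\to0$ with $x_i/|x_i|\to e$. By (L1), a subsequence of $(f,\bar y)(\cdot,x_i)/|x_i|$ converges locally uniformly on $S$ to a pair $(\xi,\zeta)$ with
$$\partial_{\bar\tau}\xi=0,\qquad\partial_\tau\zeta=0,\qquad\zeta=A_j\xi\ \text{ on }t=j,\qquad\xi(\tfrac12)=e.\tag{7.1}$$
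This pair is $O(e^{\beta|\theta|})$ for some $\beta<\pi/2$.

Solutions of (7.1) with such growth are unique. Indeed, if $e=0$, the Poisson formula for the holomorphic function $\langle\xi,\zeta\rangle$ gives
$$0=\sum_j\int_{\mathbb R}\frac{\operatorname{Re}\langle\xi,A_j\xi\rangle(j+i\theta)}{2\cosh\pi\theta}\,d\theta,$$
which forces $\xi=\zeta=0$.

We can list the solutions. In the last $n-1$ coordinates they are constants. In the first coordinate, direct substitution gives the two solutions
$$\xi_+=e^{i(\lambda_0/2-\lambda\tau)},\qquad\xi_-=i/\xi_+,\qquad\zeta_\pm=\pm\cos\lambda_0\,\overline{\xi_\pm}.$$
Their values at $\frac12$ are independent over $\mathbb R$, since $\xi_-(\frac12)/\xi_+(\frac12)=ie^{i(\lambda_1-\lambda_0)/2}$. Also $\partial_\theta\xi_\pm=\pm\lambda\xi_\pm$.

By holomorphicity, $X(x_i)/|x_i|\to\partial_\theta\xi(\frac12)$. Hence
$$X(z)=Bz+o(|z|),\tag{7.2}$$
where $B$ is diagonalizable over $\mathbb R$, with eigenvalues $\lambda,-\lambda,0,\dots,0$.

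Use real linear coordinates $(z_+,z')$ that diagonalize $B$, with $z_+$ along the $\lambda$-eigenvector $e_+$. Fix $\eta\in(0,\lambda)$. Equation (7.2) has two consequences.

* In a small ball about $0$, $\log|z|$ changes along orbits at rate at most $\lambda+\eta$. Since $V$ has finite diameter,
$$\operatorname{dist}(g_\theta z,0)\le C|z|e^{(\lambda+\eta)|\theta|}\quad\text{for all }\theta.\tag{7.3}$$
* In a small ball, the cone $|z'|\le z_+$ is forward invariant, and $\dot z_+\ge(\lambda-\eta)z_+$ on it. Hence, for small $\varrho>0$, the orbit of $\varrho e_+$ reaches the boundary of this ball at a time
$$T\le(\lambda-\eta)^{-1}\log(1/\varrho)+C.\tag{7.4}$$

**Step 3. The order of vanishing of $w$.** Let $f$ and $\tilde f$ be the leaves of $\Phi$ and $\tilde\Phi$. Define
$$\mathcal I(z)=\int_{\mathbb R}\frac{\psi(f(1+i\theta,z))}{2\cosh\pi\theta}\,d\theta,$$
and define $\tilde{\mathcal I}$ in the same way using $\tilde f$. The difference $\tilde\Phi-\Phi$ is subharmonic along $f$ and superharmonic along $\tilde f$. Therefore
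$$\tilde{\mathcal I}\le w\le\mathcal I.$$

For every $p>0$ we have $\psi\le C_p\operatorname{dist}(\cdot,0)^p$. By (L1), (L2) and (7.3),
$$\psi(f(1+i\theta,z))\le C|z|^pe^{p(\lambda+\eta)|\theta|}.$$
Since $\eta$ is arbitrary,
$$0\le w(z)\le C_p|z|^p\qquad\text{for every }0<p<\pi/\lambda.\tag{7.5}$$

The function $\tilde{\mathcal I}$ is continuous. It is positive away from $0$, because a holomorphic strip that is constant on a boundary line is constant. By (L2) and the inequality $\cosh\pi(\theta+T)\le e^{\pi T}\cosh\pi\theta$,
$$\tilde{\mathcal I}(z)\ge e^{-\pi T}\,\tilde{\mathcal I}(\tilde g_Tz)\qquad(T\ge0).$$
Taking $T$ from (7.4), we obtain for small $\varrho>0$
$$w(\varrho e_+)\ge c_p\varrho^p\qquad\text{for every }p>\pi/\lambda.\tag{7.6}$$

Suppose that $w\in\mathcal C^k$ with $k>\pi/\lambda$. Since $\pi/\lambda\notin\mathbb Z$, we may decrease $k$ so that $\lfloor k\rfloor<\pi/\lambda<k$. By (7.5), the Taylor polynomial of $w$ at $0$ of degree $\lfloor k\rfloor$ vanishes. Thus $w=O(|z|^k)$, which contradicts (7.6). ∎

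**Remark.** The same proof works with $\lambda_0=0$, $R$ fixed and $\lambda_1\to0$. Hence on every compact Kähler manifold there are potentials, arbitrarily small in $C^\infty$, whose geodesic to $0$ is not smooth. For the flat one-dimensional torus this is due to Hu [H1].

### Proof of Corollary 3

Suppose $\|\operatorname{Hess}\varphi_j\|_\infty\le\delta$. Each $\nabla\varphi_j$ vanishes somewhere, so $\|\nabla\varphi_j\|_\infty\le C\delta$. If $\delta\le\frac12$, we may take $\Lambda=2$, and (1.1) follows from
$$\arcsin\delta+C\delta^2<\pi/k.$$
This gives both lower bounds for $\delta_k$. If $K=0$, take $\Lambda=(1-\delta)^{-1}$. Then (1.1) holds for every $\delta<\sin(\pi/k)$.

Conversely, let $\sin(\pi/k)<\delta<1$. Choose $\lambda\in(\pi/k,\pi/2)$ with $\sin\lambda<\delta$ and $\pi/\lambda\notin\mathbb Z$. Theorem 2 with $\lambda_0=\lambda_1=\lambda$ gives smooth endpoints, with Hessians of norm less than $\delta$, whose geodesic is not $\mathcal C^k$. Hence $\delta_k\le\sin(\pi/k)$. ∎
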